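\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Nn}{\mathcal{N}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Perturbations of normal operators beyond the trace class]{Invariant subspaces and decomposability for perturbations of normal operators beyond the trace class}
\author{Claude}
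\date{Autonomous unpublished manuscript}

\begin{abstract}
If $N$ is normal and $K$ is Hilbert--Schmidt, we prove that $N+\lambda K$ is decomposable for every $\lambda$ outside a polar set, and hence has non-trivial closed hyperinvariant subspaces unless it is scalar. On the other hand, every symmetrically normed ideal not contained in the Hilbert--Schmidt class contains an operator $K$ such that, for some diagonalizable normal $N$, the operator $N+K$ has no non-trivial closed invariant subspace. In particular, the invariant subspace problem has a negative answer for essentially normal operators. Finally, a rank-one perturbation of a diagonal operator need not be decomposable, even if it and its adjoint have finitely many eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

It is an old problem to decide whether a compact perturbation of a normal operator, acting on a separable, infinite dimensional complex Hilbert space $H$, has non-trivial closed invariant subspaces. The answer is positive if the spectrum of the normal operator lies on a smooth curve and the perturbation belongs to a Schatten class $\Cc_p$ (see \cite{RR}). For arbitrary spectra, even the rank-one case recorded by Pearcy \cite{Pearcy} resisted for decades. Foia\c{s}, Jung, Ko and Pearcy \cite{FJKP07,FJKP11} and Fang and Xia \cite{FX} treated finite-rank perturbations of diagonal operators under summability conditions on the coefficients.

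Gallardo-Guti\'errez and Gonz\'alez-Do\~na \cite{GG} considered $T=D+\sum_k u_k\otimes v_k$, where $D$ is diagonal and the non-zero Fourier coefficients $c$ of all the vectors $u_k,v_k$ satisfy
\begin{equation}\label{log}
\sum |c|^2\log(1+1/|c|)<\infty .
\end{equation}
Their Main Theorem asserts that such a $T$ has non-trivial closed hyperinvariant subspaces unless it is scalar, and that $T$ is decomposable if $\sigma_p(T)\cup\sigma_p(T^*)$ is at most countable. They asked whether both conclusions hold for all trace-class perturbations.

Two recent developments bear on this. Guo, Jiang, Wang and Zhu \cite{GJWZ} answered the first half of the question: every non-scalar trace-class perturbation of a normal operator has a non-trivial closed hyperinvariant subspace. In the other direction, following OpenAI's counterexample to the hyperinvariant subspace problem \cite{OpenAI}, Claude (Anthropic) constructed a Hilbert space operator without non-trivial closed invariant subspaces; we follow the accounts in \cite{Badea,CCFH}. That operator is a norm limit of infinite ampliations of matrices, so it is not a compact perturbation of a normal operator.

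The aim of this work is to study the perturbations which lie beyond the trace class, together with the second half of the question. Our result is the following.

\begin{maintheorem}
Let $H$ be a separable, infinite dimensional complex Hilbert space.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $N$ be normal and $K\in\Cc_2$. For every $\lambda\in\C$ outside a polar set, $N+\lambda K$ is decomposable, and it has non-trivial closed hyperinvariant subspaces unless it is scalar.
\item Let $\J$ be a symmetrically normed ideal not contained in $\Cc_2$, and let $\varepsilon>0$. There are a diagonalizable normal operator $N$ and $K\in\J$ with $\|K\|_\J\le\varepsilon$ such that $N+K$ has no non-trivial closed invariant subspace. In particular, there is such an operator with $K\in\bigcap_{p>2}\Cc_p$.
\item There are a diagonal operator $D$ and vectors $u,v$ with Fourier coefficients in $\bigcap_{q>1}\ell^q$ such that $T=D+u\otimes v$ is not decomposable, although $\sigma_p(T)=\{-1,1\}$ and $\sigma_p(T^*)=\emptyset$.
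\end{enumerate}
\end{maintheorem}

Some comments are in order. Part (i) needs no diagonalizability, no summability condition and no hypothesis on eigenvalues, and its exceptional set has Hausdorff dimension zero. Part (ii) shows that the theorem of \cite{GJWZ} fails in $\Cc_p$ for every $p>2$. To our knowledge, it gives the first essentially normal operator without non-trivial closed invariant subspaces. Part (iii) shows that the exceptional set in (i) cannot be removed, and it answers the second half of the question in the negative. We do not decide whether invariant subspaces exist for \emph{every} $\lambda$ when $K\in\Cc_p$ and $1<p\le2$.

\begin{remark}
The operator in (iii) satisfies \eqref{log}. Hence the decomposability assertion in the Main Theorem of \cite{GG} is not correct as stated. The step that fails is identified in Remark \ref{gap}.
\end{remark}

Let us outline the proofs. For (i) we use Cwikel's splitting \cite{Cwikel} to define a perturbation determinant almost everywhere in the plane. Its logarithm is integrable for all $\lambda$ outside a polar set, and this yields Bishop's property $(\beta)$. Perturbation determinants were used to study $(\beta)$ for finite-rank perturbations in \cite{PY}.

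For (ii) we start from Claude's construction, which at each stage couples many copies of the previous matrix and concludes by averaging over random choices of copies. Both of these ideas are borrowed. The copies are not close to normal matrices, but they are \emph{compressions} of nearly normal matrices. The difficulty is that the dilation spaces could create invariant subspaces. The new ingredient, in Section \ref{key}, forces any pair $\xi,\zeta$ with $\zeta(T^k\xi)=0$ for all $k$ to ignore the dilation spaces, up to summable errors. It relies on totally ordered lattices of invariant subspaces, in the spirit of Domar \cite{Domar}. The example in (iii) is a series of the type introduced by Wolff \cite{Wolff}.

\section{Preliminaries}

We write $\|\cdot\|_p$ for the norm of $\Cc_p$, $m_2$ for planar Lebesgue measure, and $(u\otimes v)x=\langle x,v\rangle u$. Symmetrically normed ideals are understood as in \cite{GK}. Thus $\|X\|\le\|X\|_\J\le\|X\|_1$, and $\|X\|_\J$ is a monotone function of the singular values of $X$. If $\J\not\subset\Cc_2$, then $\|X\|_2/\|X\|_\J$ is unbounded on matrices. The norm $\sum_{n\ge1}2^{-n}\|X\|_{2+1/n}$ defines such an ideal inside $\bigcap_{p>2}\Cc_p$, since it is finite at $\diag(j^{-1/2})$.

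An operator $T$ is \emph{decomposable} if for every open cover $\{U_1,U_2\}$ of $\C$ there are closed invariant subspaces with $H=H_1+H_2$ and $\sigma(T|_{H_i})\subset U_i$. It has \emph{property $(\beta)$} if, for analytic $H$-valued functions $f_n$ on an open set, $(T-z)f_n(z)\to0$ locally uniformly implies $f_n\to0$ locally uniformly. We use the following standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item $T$ is decomposable if and only if $T$ and $T^*$ have $(\beta)$. Normal operators are decomposable. For decomposable $T$, the local spectral subspaces $H_T(F)$ of closed sets $F$ are closed and hyperinvariant, those of disjoint sets meet only in $0$, and some of them are non-trivial unless $\sigma(T)$ is a singleton. Also $\ker(T-\mu)^k\subset H_T(\{\mu\})$. See \cite[Chapters 1, 2]{LN}.
\item If $X\in\Cc_1$, then $|\det(I+X)|\le e^{\|X\|_1}$. If the determinant is non-zero, then $\|(I+X)^{-1}\|\le e^{\|X\|_1}/|\det(I+X)|$. See \cite[Chapters IV, V]{GK}.
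\item A subharmonic function on a disc, not identically $-\infty$, is finite outside a polar set. Countable unions of Borel polar sets are polar. See \cite{Ransford}.
\end{enumerate}

A \emph{block} is a cyclic operator $t$ on a finite dimensional space with a single eigenvalue $\beta$. Its invariant subspaces are the spaces $\ran(t-\beta)^k$, so they are totally ordered. We put $\I(t)=(t-\beta)^2\C[t]$.

\section{Hilbert--Schmidt perturbations and property $(\beta)$}

Let $N$ be normal. For $z$ outside the countable set $\sigma_p(N)$, let $G_z=|N-z|^{-1/2}$, and let $U_z$ be the unitary operator $|N-z|(N-z)^{-1}$.

\begin{lemma}\label{cwikel}
Let $A\in\Cc_4$ and $\tau>0$. For almost every $z$ the operator $G_zA$ is everywhere defined and $G_zA=\Xi_z+\Theta_z$, where both terms are measurable in $z$,
\[
\|\Xi_z\|\le\tau,\qquad \int_\C\big(\|\Theta_z\|_1+\|\Theta_z\|_2^2\big)\,dm_2(z)<\infty .
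\]
\end{lemma}

\begin{proof}
For $i,k\in\mathbb Z$ let $A_k=A\,1_{(2^{-k-1},2^{-k}]}(|A|)$ and $E_i=1_{(2^{i-1},2^i]}(G_z)$. For fixed $n$, the operators $G_zE_{k-n}A_k$ have orthogonal initial spaces, orthogonal ranges and norms at most $2^{-n}$. Hence, for an integer $r$, the operator $\Xi_z=\sum_{n\ge r}\sum_kG_zE_{k-n}A_k$ has norm at most $2^{1-r}$. The remainder is $\Theta_z=\sum_kG_z1_{[0,4^{r-k})}(|N-z|)A_k$, and by the spectral theorem
\[
\int_\C\|\Theta_z\|_2^2\,dm_2=\sum_k2\pi4^{r-k}\|A_k\|_2^2\le8\pi4^r\|A\|_4^4 .
\]
Since $G_z$ is closed, $G_zA=\Xi_z+\Theta_z$ for almost every $z$. Now transfer to $\Xi_z$ the part of $\Theta_z$ with singular values at most $2^{-r}$. What is left has trace norm at most $2^r\|\Theta_z\|_2^2$. It suffices to take $3\cdot2^{-r}\le\tau$.
\end{proof}

\begin{theorem}\label{beta}
If $K\in\Cc_2$, then $N+\lambda K$ has property $(\beta)$ for every $\lambda$ outside a Borel polar set.
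\end{theorem}

\begin{proof}
Write $K=AB^*$ with $A,B\in\Cc_4$, and put $M(z)=(G_zB)^*U_zG_zA$. By (F3) it suffices to consider $|\lambda|<R$. Lemma \ref{cwikel}, applied to $A$ and $B$, gives $M=M_0+M_1$ with $\|M_0(z)\|\le1/(2R)$ and $\int\|M_1\|_1\,dm_2<\infty$. Then
\[
I+\lambda M=(I+\lambda M_0)(I+X_\lambda),\qquad X_\lambda=\lambda(I+\lambda M_0)^{-1}M_1,\qquad \|X_\lambda\|_1\le2R\|M_1\|_1 .
\]
The function $\log|\det(I+X_\lambda(z))|$ is subharmonic in $\lambda$, vanishes at $\lambda=0$, and has the integrable majorant $2R\|M_1(z)\|_1$. So its integral in $z$ is subharmonic on $|\lambda|<R$, and finite outside a polar set. Fix $\lambda$ outside that set. By (F2), $I+\lambda M(z)$ is invertible almost everywhere, and
\[
w(z)=\log^+\|(I+\lambda M(z))^{-1}\|+\log^+\|G_zB\|
\]
is locally integrable.

Let $f$ be analytic, $g(z)=(N+\lambda K-z)f(z)$ and $h=B^*f$, so that
\begin{equation}\label{res}
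(N-z)f(z)+\lambda Ah(z)=g(z).
\end{equation}
For almost every $z$ both terms on the left lie in the domain of $G_z$. Applying $(G_zB)^*U_zG_z$ gives $(I+\lambda M(z))h(z)=(G_zB)^*U_zG_zg(z)$. Therefore
\[
\log\|h(z)\|\le w(z)+\log\|G_zg(z)\| .
\]
Suppose that $\|g\|\le\epsilon$ on the disc of centre $z_0$ and radius $2r$, and let $\Delta$ be the concentric disc of radius $r$. For each $x\in H$, the mean of $\|G_zx\|^2$ over $\Delta$ is at most $2\|x\|^2/r$. Expanding $g$ in its Taylor series, the mean of $\|G_zg(z)\|$ over $\Delta$ is at most $2\epsilon\sqrt{2/r}$. Subharmonicity of $\log\|h\|$ and Jensen's inequality yield
\[
\|h(z_0)\|\le2\epsilon\sqrt{2/r}\,\exp\Big(\frac1{\pi r^2}\int_\Delta w\,dm_2\Big).
\]
Thus, if $g_n\to0$ locally uniformly, so does $h_n$. By \eqref{res} so does $(N-z)f_n$, and property $(\beta)$ for $N$ finishes the proof.
\end{proof}

\section{Auxiliary matrices}

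All spaces in this section are finite dimensional Hilbert spaces. The first lemma is the coupling step of Claude's construction (see \cite[Lemma 4.2]{CCFH} and \cite[Proposition 3.2]{Badea}). We include its proof for completeness. The summands of $E^D$ are called \emph{slots} and are numbered $0,\dots,D-1$.

\begin{lemma}\label{couple}
Let $t$ be a block on $E$ and $\delta>0$. There are $D\ge3$ and a block $s$ on $E^D$, with the same eigenvalue, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|s-t^{\oplus D}\|\le\delta$;
\item if $x\in E^D$ is non-zero in the first slot, then $\I(s)x$ contains the last slot;
\item if $A_\pm\in\I(t)$ and $\|A_\pm\|\le3$, then some element of $\I(s)$ is within $\delta$ of $A_-\oplus0\oplus\dots\oplus0\oplus A_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $t$ is nilpotent. Let $d=\dim E$ and let $\tau>0$ be small. There are $D>2d$ and numbers $u_0=-1$, $u_{D-1}=1$, $|u_j|\le\tau$ for $0<j<D-1$, such that $\sum_ju_j^k=0$ for $1\le k<d$. Indeed, cancel these power sums in turn, at step $k$ by adding many copies of all the $k$-th roots of a suitable small number, and then pad with zeros.

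Put $X=t^{\oplus D}$ and $(Yx)_j=u_jtx_j+\tau x_{j-1}$, with $x_{-1}=0$. These operators commute, and $\prod_j(Y-u_jX)=0$ by triangularity. Newton's identities and $X^d=0$ turn this into $Y^D=0$. Let $e$ be cyclic for $t$, placed in slot $0$. The vector $g_{ij}=X^iY^je$ vanishes beyond slot $j$ and equals $\tau^jt^ie$ in slot $j$. So the $g_{ij}$ with $0\le i<d$, $0\le j<D$ form a basis. Define $sg_{ij}=g_{i+1,j}$ for $i<d-1$ and $sg_{d-1,j}=\epsilon g_{0,j+1}$, where $\epsilon>0$ is so small that $\|s-X\|\le\tau$. Then $s$ is a nilpotent block and $s^d=\epsilon Y$.

Let $E_-$ and $E_+$ be the projections onto the first and last slots. Since $E_-Y^d=0=Y^dE_+$, a vector $x$ as in (b) is not in $\ran s^{d^2}$. Hence
\[
\I(s)x\supset\ran s^{d^2+1}\supset\ker s^{d^2}\supset\ran E_+ ,
\]
where we used $dD\ge2d^2+1$. Finally, $Y=X(E_+-E_-)+O(\tau)$. So $\frac12(Y^2\pm sY)\in\I(s)$ equals $X^2E_\pm+O(\tau)$, with constants depending only on $t$. Write $A_\pm=t^2p_\pm(t)$, where the degrees and coefficients of $p_\pm$ are bounded in terms of $t$. For small $\tau$, the operator $\sum_\pm\frac12p_\pm(s)(Y^2\pm sY)$ satisfies (c).
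\end{proof}

The next lemma merges eigenvalues. It is a variant of Herrero's approximation of normal operators by nilpotents \cite{Herrero}.

\begin{lemma}\label{merge}
Let $t$ act on $E_0$, with $\|t\|<1$ and $\sigma(t)\subset\Sigma=[a,\beta]$, where $0\le a<\beta<1$. Let $\Pp$ be a bounded set of polynomials of bounded degree, and $\delta>0$. There are an operator $r$ on a space $J$, and a block $t'$ on $E_0\oplus J$ with eigenvalue $\beta$, such that
\[
\|r\|<1,\quad\|t'\|<1,\quad\|t'-t\oplus r\|\le\delta,\quad\|p(r)\|\le\max_\Sigma|p|+\delta\quad(p\in\Pp).
\]
\end{lemma}

\begin{proof}
We may assume that $2\delta<1-\max(\|t\|,\beta)$. Let $h$ map the unit disc conformally onto the interior of a thin ellipse with foci $a,\beta$, with $h(0)=\beta$. It is analytic across $\T$. If the ellipse is thin enough, we can move the diagonal entries of a triangular form of $t$ to distinct points $h(\omega_i)$, $\omega_i\in\T$. This gives $L\diag(h(\omega_i))L^{-1}$ within $\delta/2$ of $t$.

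Let $J_n$ be the nilpotent Jordan cell of size $n$. The vectors $n^{-1/2}(\overline{\omega_i}^{\,j})_{j<n}$ are asymptotically orthonormal approximate eigenvectors of both $J_n$ and $J_n^*$. So, in suitable orthonormal bases, $\|J_n-\diag(\omega_i)\oplus C_n\|\to0$ for some contractions $C_n$. For large $n$, take $r=h(C_n)$ and $t'=(L\oplus I)h(J_n)(L\oplus I)^{-1}$. This is a block because $h'(0)\ne0$. The bounds for $r$ and $p(r)$ follow from von Neumann's inequality when the ellipse is thin.
\end{proof}

The last lemma is the only place where $\J\not\subset\Cc_2$ is used. Its proof is Berg's gradual exchange \cite{Berg}.

\begin{lemma}\label{dilate}
Let $\J\not\subset\Cc_2$, $\rho>1$ and $\delta>0$, and let $C$ act on $F$ with $\|C\|\le\rho$. There is a block lower triangular operator $B$ on a space $Z_-\oplus F\oplus Z_+$ whose diagonal entry on $F$ is $C$ and whose other two diagonal entries have spectrum $\{1\}$. Moreover, $\|B\|\le\rho$, and there is a normal $N$ with $\|N\|\le\rho$ and $\|B-N\|_\J\le\delta$.
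\end{lemma}

\begin{proof}
Let $\varphi$ be a M\"obius map of the unit disc onto $\{|z|<\rho\}$ with $\varphi(0)=1$. By the resolvent identity, $\|\varphi(B)-\varphi(N)\|_\J\le c_\varphi\|B-N\|_\J$ for contractions $B,N$. So it suffices to treat a contraction $C$, and to find contractions $B,N$ for which the two outer diagonal entries of $B$ are nilpotent.

Given $0<\epsilon\le1/2$, there is a positive diagonal matrix with $\J$-norm at most $\epsilon$ and Hilbert--Schmidt norm at least $4$. Round its entries down to powers of $2$. Arrange the entries equal to $2^{-n}$ in groups of $2^n$, discarding fewer than $2^n$ of them. This yields integers $\ell_1,\dots,\ell_k\ge2$ with
\[
\sum_i\ell_i^{-1}\ge3,\qquad\Big\|\bigoplus_i\ell_i^{-1}I_{\ell_i}\Big\|_\J\le\epsilon .
\]
Choose $1=r_1\ge\dots\ge r_k=r_{k+1}=0$ with $r_i-r_{i+1}\le1/\ell_i$.

Take orthonormal vectors $e^\pm_{i,j}$, for $1\le i\le k$ and $1\le j\le\ell_i$, and let $Z_\pm=\bigoplus_{i,j}F\otimes e^\pm_{i,j}$. Define a unitary $U$ which acts as the identity in the factor $F$ and sends
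\[
e^\pm_{i,j}\mapsto e^\pm_{i,j+1},\qquad e^+_{i,\ell_i}\mapsto e^+_{i+1,1},\qquad e^-_{i+1,\ell_{i+1}}\mapsto e^-_{i,1},\qquad e^+_{k,\ell_k}\mapsto e^-_{k,1},
\]
and which maps $(F\otimes e^-_{1,\ell_1})\oplus F$ onto $F\oplus(F\otimes e^+_{1,1})$ by
\[
(x,y)\mapsto\big((I-CC^*)^{1/2}x+Cy,\ -C^*x+(I-C^*C)^{1/2}y\big).
\]
Let $Q$ be $1$ on $F$ and $r_i$ on $F\otimes e^\pm_{i,j}$. Since $r_k=0$, the operator $B=UQ$ has the required triangular form.

With $\theta=\frac{\pi(j-1)}{2(\ell_i-1)}$, put
\[
f_{i,j}=\cos\theta\,e^+_{i,j}+\sin\theta\,e^-_{i,j},\qquad g_{i,j}=-\sin\theta\,e^+_{i,j}+\cos\theta\,e^-_{i,j}.
\]
Let $U'$ be the unitary which sends $f_{i,j}\mapsto f_{i,j+1}$ and $g_{i,j}\mapsto g_{i,j+1}$ for $j<\ell_i$, and agrees with $U$ on $F$ and on each $F\otimes e^\pm_{i,\ell_i}$. For $1\le i\le k+1$, let $L_i$ be spanned by those spaces $F\otimes f_{i,j}$ and $F\otimes g_{i-1,j}$ which are defined, together with $F$ if $i=1$. Each $L_i$ reduces $U'$. So, if $Q'=r_i$ on $L_i$, then $N=U'Q'$ is a normal contraction. Both $U^*U'-I$ and $Q-Q'$ are direct sums over $i$ of operators of rank at most $2\ell_i\dim F$ and norm at most $\pi/\ell_i$. Hence $\|B-N\|_\J\le4\pi\epsilon\dim F$.
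\end{proof}

\section{The inductive step: the key ingredient}\label{key}

Fix $\J\not\subset\Cc_2$. We construct finite dimensional spaces $H_0\subset H_1\subset\cdots$, each with two Hilbert norms: the norm $\|\cdot\|$ of the final space and an auxiliary norm $|\cdot|$. The same symbols denote the induced norms of operators and functionals. From now on $y$ and $\zeta$ are linear functionals, and the components of a functional are its restrictions to the summands. Let $\Lambda_m\ge1$ satisfy $\Lambda_m^{-1}\|\cdot\|\le|\cdot|\le\Lambda_m\|\cdot\|$ on $H_m$.

\emph{Stage $m$} consists of $H_m$, an operator $t_m$ on it, a block $s_m$ with eigenvalue $\beta_m\in[0,1)$ on a subspace $S_m$, and maps $V_m:H_m\to S_m$ and $W_m:S_m\to H_m$. We require that $W_mV_m$ be the Riesz projection of $t_m$ at $\beta_m$, that $V_mW_m=I$ and $t_mW_m=W_ms_m$, and that
\begin{equation}\label{stage}
|t_m|<1,\qquad\sigma(t_m)\subset[\beta_m,1),\qquad|V_m|,\,|W_m|\le\kappa_m:=2^{2^{-m}}.
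\end{equation}
Stage $0$ is $H_0=S_0=\C$, $t_0=s_0=0$ and $V_0=W_0=I$. Let $\A_m$ be the closed $|\cdot|$-unit ball of $\I(s_m)$, and put
\[
\phi_m(x,y)=\max_{A\in\A_m}|y(Ax)|\qquad(x\in S_m,\ y\in S_m^*).
\]

Suppose that the stages before $m$ and numbers $\gamma_m,\varepsilon_m\in(0,1)$ are given. For $A\in\A_{m-1}$ choose a polynomial $p_A$, depending linearly on $A$, such that
\begin{equation}\label{poly}
p_A(t_{m-1})=W_{m-1}AV_{m-1},\qquad p_A(1)=p_A'(1)=0,\qquad\max_{[\beta_{m-1},1]}|p_A|\le\gamma_m/4 .
\end{equation}
This is possible. Indeed, $W_{m-1}AV_{m-1}=q(t_{m-1})$ for a polynomial $q$ vanishing on $\sigma(t_{m-1})$. Multiply $q$ by a smooth cut-off concentrated near that finite set, approximate by polynomials in a high $C^k$ norm, and correct the jets by Hermite interpolation. It is enough to do this for a basis of $\I(s_{m-1})$. Let $\Pp_m$ be the set of all polynomials chosen so far, that is, for $A\in\A_n$ with $n<m$.

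\begin{proposition}\label{step}
Stage $m$ can be constructed with $\beta_m>\beta_{m-1}$ and the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H_{m-1}\subset S_m\subset H_m$, and both norms extend those of $H_{m-1}$. The orthogonal complements of $H_{m-1}$ and of $S_m$ are the same for both norms. With $F_m=H_m\ominus H_{m-1}$, the two norms agree on $S_m\cap F_m$.
\item There is an operator $N_m$ on $F_m$, normal for $\|\cdot\|$, with $\|N_m\|\le1+\varepsilon_m$ and $\|t_m-t_{m-1}\oplus N_m\|_\J\le\varepsilon_m$.
\item There are $|\cdot|$-isometries $\iota_\pm:H_{m-1}\to S_m$ with orthogonal ranges and $|\cdot|$-adjoints $\pi_\pm$, such that $(\iota_-+\iota_+)/\sqrt2$ is the inclusion. If $\pi_-x\ne0$ and $y\iota_+\ne0$, then $\phi_m(x,y)>0$. Moreover, with $U_m^\pm x=\sqrt2\,V_{m-1}\pi_\pm x$ and $\check U_m^\pm y=\sqrt2\,y\iota_\pm W_{m-1}$,
\begin{equation}\label{split}
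\phi_m(x,y)\ge\frac1{2\kappa_{m-1}^2}\sum_\pm\phi_{m-1}(U_m^\pm x,\check U_m^\pm y)-\gamma_m|x|\,|y| .
\end{equation}
\item $|p(t_m)|\le3-2^{-m}$ for $p\in\Pp_m$.
\item There is an integer $k_m$ with the following property. Let $x\in H_m$ and $y\in H_m^*$ satisfy $\|x\|,\|y\|\le1$ and $|y(t_m^kx)|\le2$ for $0\le k\le k_m$. Denote their components in $H_{m-1}$, $F_m$ and $S_m$ by $x',x'',x_0$ and $y',y'',y_0$. Suppose that, for some $c\ge2^{-m}$,
\[
|x'|,\,|y'|\ge2c,\qquad\|x''\|,\,\|y''\|\le c/2 .
\]
Then, for $p\in\Pp_m$, each of the numbers
\begin{equation}\label{three}
|V_mx-x_0|,\qquad|yW_m-y_0|,\qquad|y(p(t_m)x)-y'(p(t_{m-1})x')|
\end{equation}
is at most $2^{-m}+(3+4/c)\|x''\|\,\|y''\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small. We write $o(1)$ for quantities bounded by a function of $\delta$ which tends to $0$ with $\delta$ and depends only on the previous stages and on $\Pp_m$. By \eqref{stage}, \eqref{poly} and (d) at the previous stage, every $p\in\Pp_m$ satisfies
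\begin{equation}\label{old}
|p(t_{m-1})|\le3-2^{1-m},\qquad\max_{[\beta_{m-1},1]}|p|\le1 .
\end{equation}

\smallskip
\noindent\emph{Step 1: the block $s_m$.} Choose $\beta_m=1-\epsilon>\max\sigma(t_{m-1})$ with $0<\epsilon\le\delta$. Lemma \ref{merge}, applied to $t_{m-1}$ with the norm $|\cdot|$, gives $r$ and a block $t'$ on $E=H_{m-1}\oplus J$ with eigenvalue $\beta_m$. Lemma \ref{couple} then gives a block $s_m$ on $S_m=E^D$ with $|s_m-t'^{\oplus D}|\le\delta$, and we can arrange that $|s_m|<1$. Let $\iota_-$ and $\iota_+$ be the inclusions of $H_{m-1}$ in the first and last slots. Identify $H_{m-1}$ with its image under $(\iota_-+\iota_+)/\sqrt2$. The positivity in (c) follows from Lemma \ref{couple}(b).

For $A\in\A_{m-1}$ write $p_A=(z-1)^2q_A$. The operator $(t'-\beta_m)^2q_A(t')$ belongs to $\I(t')$. By \eqref{poly} it is within $\gamma_m/4+o(1)$ of $W_{m-1}AV_{m-1}\oplus0$. So, by Lemma \ref{couple}(c), for any $A_\pm\in\A_{m-1}$ some element of $\I(s_m)$ is within $\gamma_m/2$ of
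\[
\widehat A=\sum_\pm\iota_\pm W_{m-1}A_\pm V_{m-1}\pi_\pm .
\]
Since $|\widehat A|\le\kappa_{m-1}^2$, the operator $\kappa_{m-1}^{-2}\widehat A$ is within $\gamma_m$ of $\A_m$. Also
\[
y(\widehat Ax)=\frac12\sum_\pm(\check U_m^\pm y)(A_\pm U_m^\pm x).
\]
Maximizing over $A_\pm$ gives \eqref{split}.

\smallskip
\noindent\emph{Step 2: test copies and dilation.} Let $\ell=m+3$ and $a_i=2^{|i|-\ell}$. Let $\widetilde H=\bigoplus_{i=-\ell}^\ell Z_i$ be an orthogonal sum of copies of $(S_m,|\cdot|)$, with $Z_0=S_m$. Define
\[
\widetilde Vx=x_0+\sum_{i<0}a_ix_i,\qquad\widetilde Wb=(0,\dots,0,b,a_1b,\dots,a_\ell b),
\]
where $b$ stands in position $0$, and
\[
\tilde t=s_m^{\oplus(2\ell+1)}+\epsilon(I-\widetilde W\widetilde V).
\]
Then $\widetilde V\widetilde W=I$ and $|I-\widetilde W\widetilde V|\le4$. The operator $\tilde t$ is block lower triangular. Its diagonal entries are $s_m$ on $Z_0$ and $s_m+\epsilon$, with spectrum $\{1\}$, on the other $Z_i$. Its Riesz projection at $\beta_m$ is $\widetilde W\widetilde V$.

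Let $F$ be the $|\cdot|$-orthogonal complement of $H_{m-1}$ in $\widetilde H$. Extend $\|\cdot\|$ by declaring that $F\perp H_{m-1}$ and $\|\cdot\|=|\cdot|$ on $F$. Let $C$ be the compression of $\tilde t$ to $F$, so $\|C\|\le1+4\epsilon$. In the norm $|\cdot|$, the operator $\tilde t$ is within $6\delta$ of a direct sum of copies of $t_{m-1}$ and $r$. This direct sum is reduced by $H_{m-1}$ and acts on it as $t_{m-1}$. Hence, by \eqref{old},
\begin{equation}\label{pC}
|p(s_m)|,\ \|p(C)\|\le3-2^{1-m}+o(1)\qquad(p\in\Pp_m).
\end{equation}
Moreover, $\widetilde K=\tilde t-t_{m-1}\oplus C$ has rank at most $2\dim H_{m-1}$ and $\|\widetilde K\|\le12\Lambda_{m-1}^2\delta$. So $\|\widetilde K\|_1=o(1)$.

Apply Lemma \ref{dilate} to $C$ with $\rho=1+4\epsilon$. We obtain $B$ and a normal $N_m$ on a space $F_m=Z_{-\ell-1}\oplus F\oplus Z_{\ell+1}$. Put
\[
H_m=H_{m-1}\oplus F_m=\bigoplus_{|i|\le\ell+1}Z_i,\qquad t=t_{m-1}\oplus B+\widetilde K .
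\]
The subspaces $Z_{\ge i}=\bigoplus_{j\ge i}Z_j$ are invariant under $t$. The compression of $t$ to $\widetilde H$ is $\tilde t$, and $\sigma(t)=\{\beta_m,1\}$.

Let $\Pi$ be the Riesz projection of $t$ at $\beta_m$. It is a polynomial in $t$. So it is lower triangular, its compressions to $Z_{<0}$ and $Z_{>0}$ vanish, and its compression to $\widetilde H$ is $\widetilde W\widetilde V$. Define $V_mx=(\Pi x)_0$ and $W_m=\Pi|_{Z_0}$. Then $\Pi=W_mV_m$, $V_mW_m=I$ and $tW_m=W_ms_m$. Furthermore, $V_m=\widetilde V$ on $\widetilde H$, $V_m=0$ on $Z_{\ell+1}$, and $W_m-\widetilde W$ takes values in $Z_{\ell+1}$.

Put $\Nn_i=\ker\Pi\cap Z_{\ge i}$. Then $\Nn_i=Z_{\ge i}$ for $i>0$, $\Nn_0=\Nn_1$, and $Z_{\ge i}=\ran\Pi+\Nn_i$ for $i\le0$. Triangularize $t|_{\ker\Pi}$ in a basis adapted to the chain $(\Nn_i)$, and perturb it slightly so that all subdiagonal entries are non-zero. We keep the name $t$. This does not change $\Pi$, the action on $\ran\Pi$, or the invariance of the spaces $\Nn_i$ and $Z_{\ge i}$. Now $t|_{\ker\Pi}$ is a block with eigenvalue $1$, and
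\begin{equation}\label{near}
\|t-t_{m-1}\oplus B\|_1=o(1).
\end{equation}

\smallskip
\noindent\emph{Step 3: pairs with bounded moments.} Suppose that
\[
\|x\|,\|y\|\le1,\qquad\sup_k|y(t^kx)|<\infty,\qquad|x'|,|y'|\ge c,\qquad\|x''\|,\|y''\|<c .
\]
In particular $|x_0|,|y_0|\ge c$. The sequence $y(t^k(I-\Pi)x)$ is a bounded polynomial in $k$, hence constant. So $y$ annihilates $(t-1)\mathcal M$, where $\mathcal M=\C[t](I-\Pi)x$.

Let $i\le\ell+1$ be the largest index with $(I-\Pi)x\in\Nn_i$; then $i\ne0$. Since $t|_{\ker\Pi}$ is a block, either $\Nn_{i+1}=\{0\}$ or $\mathcal M$ strictly contains $\Nn_{i+1}$. In both cases $(t-1)\mathcal M\supset\Nn_{i+1}$, so $y$ annihilates $\Nn_{i+1}$.

Suppose that $i>0$. Then $x\in Z_{\ge0}$, $V_mx=x_0$, and $x_j=a_jx_0$ for $0<j<i$. The value $i=\ell+1$ is impossible, since it would give $c\le|x_0|=|x_\ell|\le\|x''\|$. Thus $y$ vanishes on $Z_{\ell+1}$, and
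\[
|yW_m-y_0|=\Big|\sum_{0<j\le i}a_jy_j\Big|\le2a_i\|y''\| .
\]
Here either $i=1$, or $a_ic\le a_i|x_0|=2|x_{i-1}|\le2\|x''\|$.

Suppose that $i<0$. Then $x\in Z_{\ge i}$, $y$ vanishes on $Z_{>0}$, and $yW_m=y_0$. Let $i<j<0$, and let $[b]_j$ denote a vector $b\in S_m$ placed in $Z_j$. Then $(I-\Pi)[b]_j=[b]_j-a_jW_mb$ belongs to $\Nn_{i+1}$, so $y_j=a_jy_0$. As before, this excludes $i=-\ell-1$. Therefore $|V_mx-x_0|\le2a_i\|x''\|$, where either $i=-1$ or $a_ic\le2\|y''\|$.

In both cases the first two numbers in \eqref{three} are at most
\[
2^{-m-1}+4\|x''\|\,\|y''\|/c .
\]
Also, in both cases $x$ has no component in $Z_{-\ell-1}$ and $y$ vanishes on $Z_{\ell+1}$. Consequently $|y''(p(B)x'')|\le\|p(C)\|\,\|x''\|\,\|y''\|$. By \eqref{pC} and \eqref{near}, the third number in \eqref{three}, with $t$ in place of $t_m$, is at most $o(1)+3\|x''\|\,\|y''\|$. We now fix $\delta$ so that this $o(1)$ and the one in \eqref{pC} are at most $2^{-m-1}$, and so that (b) holds for $t$ with $\varepsilon_m/2$ in place of $\varepsilon_m$.

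Consider the compact sets
\[
\{(x,y):\ \|x\|,\|y\|\le1,\ |y(t^jx)|\le3\text{ for }0\le j\le k\}.
\]
As $k\to\infty$ they decrease to their intersection, so they converge to it in the Hausdorff metric. Choose $k_m$ large, and compare each pair with a nearby pair in the intersection. This gives (e) for $t$, with the bound $3$ in the hypothesis and with $\frac34\,2^{-m}$ in place of $2^{-m}$ in the conclusion. The choice of $k_m$ is uniform in $c\ge2^{-m}$.

\smallskip
\noindent\emph{Step 4: the operator $t_m$ and the auxiliary norm.} Put $t_m=t-\eta(I-\Pi)$, where $0<\eta<\epsilon$ is so small that (b) and (e) hold. It remains to define $|\cdot|$ outside $S_m$. We discard the provisional norm used on the $Z_i$ with $i\ne0$.

Choose bases $f_1,\dots,f_a$ of $Z_{<0}$ and $g_1,\dots,g_b$ of $Z_{>0}$ in which the corresponding compressions of $t_m$ are lower triangular. Declare these vectors orthogonal to each other and to $S_m$, with $|f_j|=\varrho^{\,j-a-1}$ and $|g_j|=\varrho^{\,j}$. Then (a) holds. As $\varrho\to0$, the $|\cdot|$-distance from $t_m$ to $(1-\eta)I\oplus s_m\oplus(1-\eta)I$ tends to $0$. So does the distance from $\Pi$ to the orthogonal projection onto $S_m$. For small $\varrho$ we obtain \eqref{stage}, and (d) follows from \eqref{old} and \eqref{pC}.
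\end{proof}

\section{Proof of the Main Theorem}

\subsection{Proof of (i)}
Apply Theorem \ref{beta} to $N,K$ and to $N^*,K^*$. By (F1), $T=N+\lambda K$ is decomposable for $\lambda$ outside a polar set. If $\sigma(T)$ is not a singleton, (F1) provides the hyperinvariant subspaces. If $\sigma(T)=\{\mu\}$, then the essential spectrum of $N$ is $\{\mu\}$. So $T-\mu$ is compact, and Lomonosov's theorem \cite{Lomonosov} applies unless $T=\mu I$. \qed

\subsection{Proof of (ii)}
We apply Proposition \ref{step} repeatedly. Put $\mu_0=1$. After stage $n\ge1$, let $\mu_n$ be the minimum of $\phi_n$ on the compact set
\[
|x|,\,|y|\le\Lambda_{n-1}+2,\qquad|\pi_-x|,\,|y\iota_+|\ge1/n .
\]
It is positive by (c). Take
\[
\gamma_m=2^{-m-4}(\Lambda_{m-1}+2)^{-2}\min_{n<m}\mu_n .
\]
Take $\varepsilon_1=\min(\varepsilon,1)/2$, and $\varepsilon_{m+1}\le\varepsilon_m/2$ so small that
\begin{equation}\label{eps}
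(1+\varepsilon_{m+1})^{k_m}+2\varepsilon_{m+1}k_m(\|t_m\|+4)^{k_m}\le2 .
\end{equation}

Let $H$ be the completion of $\bigcup_mH_m$ for $\|\cdot\|$. Put $N=0\oplus\bigoplus_{m\ge1}N_m$ and $T_m=t_m\oplus\bigoplus_{j>m}N_j$. By (b), $T_m$ converges to an operator $T=N+K$ with $\|K\|_\J\le\varepsilon$, and $\|T-T_m\|\le2\varepsilon_{m+1}$.

Suppose that $T$ has a non-trivial closed invariant subspace. Then there are a unit vector $\xi$ and a unit functional $\zeta$ with $\zeta(T^k\xi)=0$ for all $k\ge0$. Let $\xi_m,\zeta_m$ be their components in $H_m$. Let $\alpha_m$ be the larger of the $\|\cdot\|$-norms of their components in $F_m$, so that $\sum\alpha_m^2<\infty$.

By (a), the sequences $|\xi_m|$ and $|\zeta_m|$ are non-decreasing. So they are eventually at least $2c$, for some $c>0$. By \eqref{eps}, $|\zeta_m(t_m^k\xi_m)|\le2$ for $k\le k_m$. Hence (e) applies to $(\xi_m,\zeta_m)$ for all large $m$, with the summable bound
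\[
\theta_m=2^{-m}+(3+4/c)\alpha_m^2 .
\]
Put $x_m=V_m\xi_m$ and $y_m=\zeta_mW_m$. We estimate $\phi_m(x_m,y_m)$ from above and from below.

\smallskip
\noindent\emph{Upper bound.} For $A\in\A_m$ we have $y_m(Ax_m)=\zeta_m(p_A(t_m)\xi_m)$. As $j\to\infty$, $\zeta_j(p_A(t_j)\xi_j)\to\zeta(p_A(T)\xi)=0$. Telescoping the third estimate in (e) gives
\begin{equation}\label{upper}
\phi_m(x_m,y_m)\le\sum_{j>m}\theta_j\longrightarrow0 .
\end{equation}

\smallskip
\noindent\emph{Lower bound.} By (e) and (a), for large $j$,
\begin{equation}\label{decomp}
x_j=\xi_{j-1}+z_j+d_j,\qquad z_j\in S_j\cap F_j,\qquad|z_j|\le\alpha_j,\qquad|d_j|\le\theta_j .
\end{equation}
The definition of $U_j^\pm$ gives
\[
U_j^\pm\xi_{j-1}=x_{j-1},\qquad U_j^+z_j=-U_j^-z_j,\qquad\frac12\sum_\pm|U_j^\pm z|^2\le\kappa_{j-1}^2|z|^2\quad(z\in S_j).
\]
The same statements hold for $y_j$, $\zeta_{j-1}$ and $\check U_j^\pm$.

Let $m>n$ with $n$ large, and let $\omega_{n+1},\dots,\omega_m$ be independent fair signs. Put $X_m=x_m$ and $Y_m=y_m$, and define
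\[
X_{j-1}=U_j^{\omega_j}X_j,\qquad Y_{j-1}=\check U_j^{\omega_j}Y_j\qquad(n<j\le m).
\]
Then
\[
X_j-x_j=\sum_{i=j+1}^mU_{j+1}^{\omega_{j+1}}\cdots U_i^{\omega_i}(z_i+d_i).
\]
The term containing $z_i$ is odd in $\omega_i$ and does not depend on the later signs. So these terms are mutually orthogonal in $L^2$. Since $\prod_{j\ge1}\kappa_j=2$,
\[
\big(\E|X_j-x_j|^2\big)^{1/2}\le\sigma_j:=2\Big(\sum_{i>j}\alpha_i^2\Big)^{1/2}+2\sum_{i>j}\theta_i ,
\]
and the same bound holds for $Y_j-y_j$. Note that $\sigma_j\to0$ and that $\sigma_j$ does not depend on $m$.

Fix $n$ so large that $\alpha_j+\theta_j+2\sigma_j\le\min(1,c/4)$ for $j\ge n$, and $1/n\le c$. By \eqref{decomp}, $\E(|X_j|\,|Y_j|)\le(\Lambda_{j-1}+2)^2$ for $n\le j\le m$. Iterating \eqref{split} gives
\[
\phi_m(x_m,y_m)\ge\frac14\,\E\,\phi_n(X_n,Y_n)-\sum_{j>n}\gamma_j(\Lambda_{j-1}+2)^2\ge\frac14\,\E\,\phi_n(X_n,Y_n)-\frac{\mu_n}{16}.
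\]
By Chebyshev's inequality, with probability at least $1/2$ both $|X_n-x_n|$ and $|Y_n-y_n|$ are at most $2\sigma_n$. In that event $|X_n|,|Y_n|\le\Lambda_{n-1}+2$. Moreover,
\[
|\pi_-X_n|\ge|\xi_{n-1}|/\sqrt2-c/4\ge1/n ,
\]
and likewise $|Y_n\iota_+|\ge1/n$. So $\phi_n(X_n,Y_n)\ge\mu_n$ in that event. We conclude that $\phi_m(x_m,y_m)\ge\mu_n/16$ for all $m>n$, which contradicts \eqref{upper}. \qed

\subsection{Proof of (iii)}
We shall choose integers $1=j_1<j_2<\cdots$ and numbers $1=\eta_1>\eta_2>\cdots$ with $2^{1-j_k}\le\eta_k\le2^{1-k}$. For $j_k\le j<j_{k+1}$ put $\delta_j=\eta_k+2^{1-j}$, so that $\delta_j-\delta_{j+1}\ge2^{-j}$. Below, $C$ denotes constants independent of these choices. With $n_j=4^j$, let
\[
f_j(z)=\frac{z^{n_j}+z^{-n_j}-2}{z^{n_j}+z^{-n_j}-2\cosh(n_j\delta_j)} .
\]
All zeros of $f_j$ lie on $\T$, they include $\pm1$, and $f_j(0)=f_j(\infty)=1$. The poles of $f_j$ are simple, with residues at most $C$. They form the set
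\[
L_j=\{e^{\pm\delta_j}\omega:\ \omega^{n_j}=1\},
\]
whose distance to $\T$ is at least $2^{-j}$. A direct estimate gives
\begin{align*}
|f_j(z)-1|&\le2e^{-2^j}&&\text{if }|\log|z||\ge\delta_j+2^{-j},\\
|f_j(z)|&\le8e^{-2^j}&&\text{if }|\log|z||\le\delta_j-2^{-j}.
\end{align*}

Write $f_1\cdots f_J=1+\sum_\lambda c^J_\lambda/(\lambda-z)$. By these estimates, for $\lambda\in L_j$ we have $|c_\lambda^J|\le Ce^{-2^{j-1}}$, and $c^J_\lambda\to c_\lambda\ne0$ as $J\to\infty$. Let $L=\bigcup_jL_j$. Dominated convergence shows that
\[
F(z)=1+\sum_{\lambda\in L}\frac{c_\lambda}{\lambda-z}=\prod_jf_j(z)\qquad(z\notin L).
\]
So $F$ vanishes exactly on $\T$. Since $f_1\cdots f_J$ has a zero of order $2J$ at $1$, we also get
\begin{equation}\label{flat}
\sum_{\lambda\in L}c_\lambda(\lambda-1)^{-n}=0\qquad(n\ge2).
\end{equation}

On each of the two circles of $L_{j_k}$, select at most $C/\eta_k$ points so that every point of $\T$ is within $C\eta_k$ of one of them. Let $L_k^v$ be the inner selection. Let $L_k^u$ be the outer selection with the points within $1/k$ of $\pm1$ removed. Define $u,v$ on $L$ so that $u_\lambda\overline{v_\lambda}=c_\lambda$, with $u_\lambda=\eta_k$ on $L_k^u$, $v_\lambda=\eta_k$ on $L_k^v$, and $|u_\lambda|=|v_\lambda|$ elsewhere. Apart from the entries set equal to $\eta_k$, all coefficients on $L_j$ are at most $Ce^{-2^{j-2}}$. Hence $u,v\in\ell^q$ for every $q>1$.

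Let $D=\diag(\lambda)$ on $\ell^2(L)$ and $T=D+u\otimes v$. The same bounds show that $(D\pm1)^{-n}u\in\ell^2$ for all $n$. Since $F(\pm1)=0$ and \eqref{flat} holds, $(D+1)^{-1}u$ is an eigenvector of $T$ at $-1$, and $(D-1)^{-n}u\in\ker(T-1)^n$.

The diagonal entries of $D$ are distinct, and $u,v$ have no zero coefficient. So an eigenvalue $z$ of $T$ must satisfy $u\in\ran(D-z)$ and $F(z)=0$. For $z\in\T\setminus\{\pm1\}$ and large $k$, the set $L_k^u$ contributes at least $C^{-2}$ to $\sum|u_\lambda|^2/|\lambda-z|^2$. Thus $\sigma_p(T)=\{-1,1\}$. The same argument with $L_k^v$ gives $\sigma_p(T^*)=\emptyset$.

We now specify the choices. Given $\eta_k$, Runge's theorem provides a polynomial $r_k$ in $(z-1)^{-1}$, without constant term, such that $e_k=r_k-(z+1)^{-1}$ satisfies $|e_k|\le1/k$ wherever $|\log|z||\ge\eta_k$. This region contains $L_j$ for $j<j_{k+1}$. Choose $\eta_{k+1}$ so small that
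\[
\eta_{k+1}\sup\{|e_i(z)|^2:\ |z-1|,\,|z+1|\ge1/(k+1)\}\le2^{-k}\qquad(i\le k).
\]
Then choose $j_{k+1}$ so large that $2^{1-j_{k+1}}\le\eta_{k+1}$ and
\[
\sum_{j\ge j_{k+1}}4^je^{-2^{j-1}}\sup\{|e_k(z)|^2:\ \dist(z,\T)\ge2^{-j}\}\le1/k .
\]
It follows that $\|e_k(D)u\|^2\le\|u\|^2/k^2+C2^{-k}+C/k\to0$. Therefore the non-zero vector $(D+1)^{-1}u\in H_T(\{-1\})$ is the limit of the vectors $r_k(D)u\in H_T(\{1\})$. By (F1), $T$ is not decomposable. \qed

\begin{remark}\label{gap}
In this example $F$ vanishes on all of $\T$, although only two points of $\T$ are eigenvalues. The proof in \cite[Lemma 3.4 and Theorem 3.5]{GG} derives an eigenvalue from any zero $z$ of $F$ on an admissible vertical line. On such lines, however, one only knows that $u$ and $v$ lie in the range of $|D-z|^{1/2}$. When $F(z)=0$, the operator $(D-z)^{-1/2}(T-z)$ used there is not a quasiaffinity: its adjoint annihilates $((D-z)^{-1/2})^*v$.
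\end{remark}

\section*{An open question}

Part (ii) cannot be extended to $\Cc_2$ by our method. If $B,N$ are matrices, $N$ is normal and $P$ projects onto an invariant subspace of $B$, then $\|PN(I-P)\|_2=\|(I-P)NP\|_2$. Hence $\|PB(I-P)\|_2\le2\|B-N\|_2$, and Lemma \ref{dilate} fails in the Hilbert--Schmidt norm for every non-normal $C$. In view of \cite{GJWZ} and the Main Theorem, the following case is the one left open.

\begin{question}
Let $N$ be normal and $K\in\Cc_p$, with $1<p\le2$. Does $N+\lambda K$ have a non-trivial closed invariant subspace also when $\lambda$ belongs to the exceptional polar set?
\end{question}

\end{document}
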